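\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\avr}{AVR}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\SO}{SO}

\title[Unbounded topology at large volume]{Unbounded topology and exotic spheres at large volume in positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

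\begin{abstract}
Perelman and Menguy showed that a lower Ricci bound together with some positive lower volume bound does not control topology. We show that in high dimensions this persists up to a large, explicit fraction of the maximal volume. There are closed $n$-manifolds with $\ric\ge(n-1)g$, volume at least $(\sqrt{2/e}-C/n)\vol(\S^n)$ and arbitrarily large Betti numbers. There are also complete manifolds with $\ric>0$, infinite topological type and the same lower bound on the asymptotic volume ratio. The constant $\sqrt{2/e}=0.857\ldots$ is the limiting volume ratio of a product of two equal spheres, and we prove that it is optimal in the symmetry class of our even-dimensional closed examples. The same construction gives every high-dimensional exotic sphere that bounds a parallelizable manifold a metric with $\ric\ge(n-1)g$ and volume at least $(2/e-C/n)\vol(\S^n)$.
\end{abstract}

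\maketitle

\section{Introduction}

Under a lower Ricci bound, what can be said about the topology of a manifold depends on how large its volume is. For a closed manifold $(M^n,g)$ with $\ric\ge(n-1)g$, and for a complete open one with $\ric\ge0$, set respectively
\[
\cV(M,g)=\frac{\vol(M,g)}{\vol(\S^n)},\qquad
\avr(M,g)=\lim_{R\to\infty}\frac{\vol(B_R(p))}{\vol(B_R(0)\subset\R^n)}.
\]
Both ratios are at most $1$. Perelman \cite{Per94} and Cheeger--Colding \cite{CC97} proved that if the ratio is close enough to $1$, depending on $n$, then $M$ is diffeomorphic to $\S^n$ or to $\R^n$. Munn \cite{Munn} extracted explicit constants from Perelman's argument for open manifolds. The optimal constant in the sphere theorem is unknown for $n\ge4$; see the discussion in \cite{LMZ}, where the K\"ahler analogue is determined. In the opposite direction, Perelman \cite{Per97} constructed closed four-manifolds with unbounded second Betti number and $\cV$ bounded away from zero, and Menguy \cite{Men} constructed open manifolds of infinite topological type with $\avr>0$. Further noncollapsed examples appear in \cite{CN,Rei}. These works aim at some positive volume bound, rather than a large one.

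Between the two regimes lies the value $1/2$. Above it, $M$ is simply connected, by Bishop's inequality in the closed case and by \cite{And,PLi} in the open case. If moreover $M$ is closed with sectional curvature at least $1$, it is homeomorphic to a sphere \cite{GS}. The latter fails for Ricci curvature, since the Einstein metric on $\S^p\times\S^p$ has volume ratio
\begin{equation}\label{eq:v2p}
v_{2p}=\Big(\frac{p-1}{2p-1}\Big)^p\,\frac{\vol(\S^p)^2}{\vol(\S^{2p})}=\sqrt{2/e}+O(1/p).
\end{equation}
This leaves two questions. How large can the volume ratio be if the topology is unbounded, and in particular, does a ratio above $1/2$ allow only finitely many topological types? Does it at least force a homotopy sphere to be standard?

Our first result shows that in high dimensions unbounded topology costs asymptotically no more volume than a single product of spheres.

\begin{theorem}[Unbounded Betti numbers]\label{thm:closed}
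There are absolute constants $C$ and $n_0$ such that, for every $n\ge n_0$ and every $b$, there is a closed simply connected manifold $(M^n,g)$ with
\[
\ric\ge(n-1)g,\qquad \cV(M,g)\ge\sqrt{2/e}-C/n,\qquad b_{\lfloor n/2\rfloor}(M)\ge b.
\]
\end{theorem}

We know of no manifolds other than spheres whose volume ratios stay a fixed amount above $\sqrt{2/e}$ as $n\to\infty$. The same constant appears for open manifolds.

\begin{theorem}[Infinite topological type]\label{thm:open}
There are absolute constants $C$ and $n_0$ such that, for every $n\ge n_0$, there is a complete manifold $(M^n,g)$ with
\[
\ric>0,\qquad \avr(M,g)\ge\sqrt{2/e}-C/n,\qquad b_{\lfloor n/2\rfloor}(M)=\infty.
\]
\end{theorem}

For $n=2p+2$, the metrics in Theorem \ref{thm:closed} are invariant under $\SO(p+1)\times\SO(p+1)$, and their homology is produced by a growing number of fixed points. For such actions the constant cannot be improved.

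\begin{theorem}[Optimality under symmetry]\label{thm:opt}
Let $p\ge2$, $n=2p+2$ and $v>v_{2p}$. Let $(M^n,g)$ be closed and connected, with $\ric\ge(n-1)g$ and $\cV(M,g)\ge v$. If $\SO(p+1)\times\SO(p+1)$ acts isometrically on $M$ with principal isotropy group $\SO(p)\times\SO(p)$, then the number of fixed points is bounded in terms of $n$ and $v$.
\end{theorem}

In this class the threshold is therefore $\sqrt{2/e}+O(1/n)$. We do not prove an upper bound without symmetry, so the optimal constant in the sphere theorem remains open. The constants $C$ and $n_0$ are effective, but we have not computed them.

The second question also has a negative answer. Exotic spheres bounding parallelizable manifolds carry metrics of positive Ricci curvature by Wraith \cite{Wra} and Boyer--Galicki--Nakamaye \cite{BGN}. In high dimensions we obtain such metrics with volume ratio close to $2/e=0.735\ldots$.

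\begin{theorem}[Exotic spheres of large volume]\label{thm:exotic}
There are absolute constants $C$ and $n_0$ such that every homotopy sphere of odd dimension $n\ge n_0$ that bounds a parallelizable manifold has a metric with
\[
\ric\ge(n-1)g\qquad\text{and}\qquad \cV\ge 2/e-C/n.
\]
\end{theorem}

All the examples are families of quadrics $Q(x)=\ve f(z)$, parametrized by $z$ in a space of dimension at most three. We place the family in a warped product in which it is almost minimal, and give the warped product just enough Ricci curvature to cancel the square of the second fundamental form. For $k$ real equations, the quadric cone has density about $2^{k/2}$, and the curvature of the ambient space costs a factor of about $e^{-k/2}$ in volume. The main difficulty is that the number of scales is unbounded as $\ve\to0$. A fixed loss in the radial Ricci curvature at every scale, however small, would destroy the volume bound. We avoid it by using the tangency condition to bound radial errors by angular ones.

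Several ingredients have precedents. The underlying manifolds are a case of the product construction of Kauffman--Neumann \cite{KN}. Hern\'andez-Andrade \cite{Her} obtained positive Ricci curvature on Brieskorn manifolds, viewed as submanifolds, by adding many quadratic terms. Our fibers imitate B\"ohm's Ricci-flat metrics \cite{Boh}, and our local model near a singular fiber imitates the Calabi--Yau metrics on $\C^n$ of Li, Conlon--Rochon and Sz\'ekelyhidi \cite{YLi,CR,Sze}, although we use none of these existence theorems. Warping by a small power of the distance, to create extra Ricci curvature near a singular set, is a standard device; see for instance \cite{HNW}.

\subsection*{Organization of the paper}
Section \ref{sec:local} contains the curvature estimate and the resulting filling construction. Section \ref{sec:top} proves Theorems \ref{thm:closed} and \ref{thm:open}, and then Theorem \ref{thm:opt}. Section \ref{sec:exotic} proves Theorem \ref{thm:exotic}.

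\section{Families of quadrics with positive Ricci curvature}\label{sec:local}

Let $k\in\{1,2\}$ and $j\in\{1,2,3\}$, let $\ell$ be a large integer, and put
\[
m=2\ell-1,\qquad d=m-k,\qquad n=d+j+1.
\]
For $x=(x',x'')\in\R^\ell\times\R^\ell$ let
\[
Q_1(x)=|x'|^2-|x''|^2,\qquad Q_2(x)=2\la x',x''\ra,\qquad Q=(Q_a)_{1\le a\le k}.
\]
Then $Q_a(x)=\la P_ax,x\ra$, where the $P_a$ are symmetric and trace-free and $P_aP_b+P_bP_a=2\delta_{ab}I$. For $\theta\in\S^m$ we write $Y_a=Q_a(\theta)$ and $U_a=P_a\theta-Y_a\theta\in\theta^\perp$. On $\S^m$ the gradient of $Y_a$ is $2U_a$, and its Hessian is $2(P_a-Y_aI)$ restricted to $\theta^\perp$. Since $k\le2$,
\begin{equation}\label{eq:cliff}
P_cP_aP_b\in\{\pm P_1,\dots,\pm P_k\},\qquad \sum_bP_bP_aP_b=(2-k)P_a.
\end{equation}

\subsection{The quadrics}

\begin{lemma}\label{lem:V}
The $d$-manifold $V=\{Y=0\}\subset\S^m$ satisfies
\[
\ric_V\ge(d-1-k)g_V,\qquad \frac{\vol(V)}{\vol(\S^d)}=2^{k/2}+O(1/m).
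\]
\end{lemma}

\begin{proof}
The vectors $P_a\theta$ form an orthonormal normal frame along $V$. The shape operators are, up to sign, the compressions of $P_a$ to $TV$. They have norm at most $1$ and are trace-free by \eqref{eq:cliff}, so the Gauss equation gives the first claim. For $k=1$, $V$ is a product of two spheres of radius $1/\sqrt2$, and the second claim is Stirling's formula. For $k=2$, $V$ is the link of the complex quadric $\sum(x_i'+\sqrt{-1}\,x_i'')^2=0$, and the ratio is its multiplicity $2$.
\end{proof}

Let $(B^j,g_B)$ be closed, and let $f:B\to\R^k$ be smooth with regular value $0$. For small $\tau>0$,
\[
X_f=\{(x,z)\in D^{2\ell}\times B:\ Q(x)=\tau f(z)\}
\]
is a smooth compact $n$-manifold, because $dQ$ is onto for $x\ne0$. Nearest point projection in $\S^m$ identifies $\partial X_f$ with $V\times B$. By Ehresmann's theorem, $X_f$ with this identification does not depend on $\tau$, and is unchanged when $f$ is deformed through maps with regular value $0$. Multiplying $f$ by the positive definite matrix $(\la df_a,df_b\ra+|f|^2\delta_{ab})^{-1/2}$, we may thus assume that the $df_a$ are orthonormal on $\{f=0\}$. Then for some constant $C_f$,
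\begin{equation}\label{eq:f}
|\la df_a,df_b\ra-\delta_{ab}|\le C_f|f|,\qquad |\nabla^2f|\le C_f\quad\text{on }B.
\end{equation}

\subsection{The ambient metric}
Let $K\ge1$ be an absolute constant to be chosen, let $m\ge K+1$ be large, and let $0<\rho\le m^{-2}$. Up to the end of the proof of Proposition \ref{prop:main}, the letter $C$ and the constants in $O(\cdot)$ are absolute. In particular, they do not depend on $K$.

For $0<\ve\le r_0\le1/2$ and $0\le r\le r_0$, define
\[
W=\sqrt{r^2+\ve^2},\qquad \delta=\ve/W,\qquad t=r^2/W^2=1-\delta^2,
\]
\[
h=\frac K{m^2}(1-\delta)+\rho\,(W^{1/4}-\ve^{1/4}),\qquad
\sigma=\frac K{m^2}\,\delta+\frac\rho4\,W^{1/4}.
\]
Direct computation gives
\begin{equation}\label{eq:h}
h'=\frac{r\sigma}{W^2},\qquad |h''|\le\frac{2\sigma}{W^2},\qquad
\frac{Kt}{2m^2}\le h\le\frac tm,\qquad \sigma\le\frac{K+1}{m^2}\le\frac1m.
\end{equation}
Since $\sigma\ge\rho W^{1/4}/4\ge\rho\ve^{1/4}/4$, we can take first $r_0$ and then $\ve$ so small that
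\begin{equation}\label{eq:small}
W^2\max_B|\mathrm{Rm}_B|\le\sigma,\qquad C_f\,\ve\le\sigma^2\qquad\text{for }0\le r\le r_0.
\end{equation}
On $\{|x|\le r_0\}\times B$, with $x=r\theta$, consider
\[
\bar g=dr^2+\phi^2g_{\S^m}+w^2g_B,\qquad
\phi(r)=\int_0^r\Big(1-\frac{kt}{2m}-h\Big),\qquad w=1+\frac K{m^2}-h.
\]
This metric is smooth, since $\phi$ is odd with $\phi'(0)=1$ and $w$ is even. Put $\mu=r/\phi$. By \eqref{eq:h} and the concavity of $\phi$,
\begin{equation}\label{eq:phi}
0\le1-\phi'\le\frac{Ct}m,\qquad 0\le\mu-1\le\frac{Ct}m,\qquad
|r\phi''|+|r\mu'|+|w-1|\le\frac Cm.
\end{equation}

At a point with $r>0$ we decompose a tangent vector as $\xi=\xi_r\partial_r+\xi_\theta+\xi_B$. We identify $\partial_r$ with $\theta$, and the spherical directions isometrically with $\theta^\perp$. Then $\hat\xi=\xi_r\theta+\xi_\theta$ is a vector in $\R^{2\ell}$. For a unit vector $\xi$, set
\[
E(\xi)=|\xi_\theta|^2+\delta^2\xi_r^2,\qquad D(\xi)=|\xi_\theta|^2+\delta.
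\]
The main terms in the Gauss equation will be $\pm kE$, and the errors will be bounded by $C(D/m+\sigma)$.

\begin{lemma}\label{lem:amb}
If $K$ and $m$ are sufficiently large, then for all unit vectors $\xi,\nu$,
\begin{align}
W^2\,\overline{\ric}(\xi,\xi)&\ge kE(\xi)+\frac K{4m}D(\xi)+\frac m4\,\sigma,\label{eq:ambric}\\
W^2\,\overline{\mathrm{Rm}}(\xi,\nu,\nu,\xi)&\le\frac Cm D(\xi)+C\sigma.\label{eq:ambsec}
\end{align}
\end{lemma}

\begin{proof}
The curvature operator of $\bar g$ is block diagonal. On the blocks of type $r\theta$, $\theta\theta$, $\theta B$ and $rB$, its eigenvalues multiplied by $W^2$ are
\begin{gather*}
-W^2\frac{\phi''}\phi=\mu\Big(\frac{k\delta^2}m+\sigma\Big),\qquad
W^2\frac{1-\phi'^2}{\phi^2}\le\frac Cm,\\
-W^2\frac{\phi'w'}{\phi w}=\sigma\big(1+O(1/m)\big),\qquad
-W^2\frac{w''}w=O(\sigma).
\end{gather*}
On the remaining block its norm is at most $C\sigma/W^2$, by \eqref{eq:small}. This gives \eqref{eq:ambsec}, because $|\xi_\theta\wedge\nu_\theta|\le|\xi_\theta|$.

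By \eqref{eq:h} we have $1-\phi'\ge\gamma t$, where $\gamma=\frac k{2m}+\frac K{2m^2}$. As $\phi\le r$,
\[
(m-1)W^2\frac{1-\phi'^2}{\phi^2}\ge(m-1)\gamma(2-\gamma)\ge k+\frac{K-C}m.
\]
Taking traces, we obtain
\[
W^2\,\overline{\ric}(\xi,\xi)\ge kE(\xi)+\frac{K-C}m|\xi_\theta|^2+\frac m2\,\sigma\,(\xi_r^2+|\xi_B|^2).
\]
For large $K$ we have $\frac{K-C}m\ge\frac K{4m}+\frac m2\sigma$. Also $\frac m4\sigma\ge\frac K{4m}\delta$. These two inequalities yield \eqref{eq:ambric}.
\end{proof}

\subsection{An almost minimal submanifold}
Define
\[
\kappa=\frac{\mu^2+(2-k)t/m}{\mu\phi'},\qquad
\lambda(r)=\exp\int_0^r\frac{2(\kappa(s)-1)}s\,ds.
\]
Both are smooth even functions. By \eqref{eq:phi}, $0\le\kappa-1\le Ct/m$ and $|r\kappa'|\le C/m$. Hence $\lambda\ge1$ is nondecreasing, and
\begin{equation}\label{eq:lambda}
0\le\ve^2(1-\lambda^{-2})\le2\ve^2\log\lambda\le Cr^2/m.
\end{equation}
Our submanifold is
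\[
\Sigma_\ve=\{F=0\},\qquad F_a(x,z)=\tfrac12\lambda(r)Q_a(x)-\ve f_a(z).
\]
The factor $\lambda$ is chosen to cancel the leading term of the mean curvature.

Put $N_a=\lambda^{-1}\bar\nabla F_a$ and $\cH_a=\lambda^{-1}\bar\nabla^2F_a$. Since $(\frac12\lambda r^2)'=\kappa\lambda r$,
\[
N_a=r(\kappa Y_a\theta+\mu U_a)+Z_a,\qquad Z_a=-\ve\lambda^{-1}\bar\nabla f_a.
\]

\begin{lemma}\label{lem:basic}
The following hold at each point of $\Sigma_\ve$ with $r>0$.
\begin{enumerate}
\item[(a)] $G_{ab}:=\la N_a,N_b\ra=W^2(\delta_{ab}+O(1/m))$, and $|Z_a|/W\le\delta+C(\delta/m+\sigma)$.
\item[(b)] There are $c_1,c_2,c_3=1+O(1/m)$ such that, for all unit vectors $\xi,\eta$,
\begin{align*}
\cH_a(\xi,\eta)={}&c_1Y_a\xi_r\eta_r+c_2\big(\xi_r\la U_a,\eta_\theta\ra+\eta_r\la U_a,\xi_\theta\ra\big)\\
&+c_3\la P_a\xi_\theta,\eta_\theta\ra+\frac{(2-k)t}m\,Y_a\la\xi_\theta,\eta_\theta\ra+O(\sigma).
\end{align*}
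\item[(c)] Every unit vector $\xi$ tangent to $\Sigma_\ve$ satisfies
\[
|Y||\xi_r|\le C(|\xi_\theta|+\delta+\sigma),\qquad
|\la U_a,\xi_\theta\ra|\le C(|Y||\xi_r|+\delta+\sigma).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On $\Sigma_\ve$ we have $\ve|f|=\frac12\lambda r^2|Y|$. Thus \eqref{eq:f} and \eqref{eq:small} give
\[
\la Z_a,Z_b\ra=\frac{\ve^2}{\lambda^2w^2}\,\delta_{ab}+O(\sigma^2r^2).
\]
Part (a) follows from this, from \eqref{eq:lambda}, and from $\la P_a\theta,P_b\theta\ra=\delta_{ab}$.

The formula for the Hessian in a warped product gives the displayed terms in (b), with
\[
c_1=\kappa(2\kappa-1)+r\kappa',\qquad c_2=\mu(2\kappa-\mu\phi'),\qquad c_3=\mu^2.
\]
The coefficient of $Y_a\la\xi_\theta,\eta_\theta\ra$ is $\kappa\mu\phi'-\mu^2=(2-k)t/m$. The other nonzero components are
\begin{align*}
\cH_a(\partial_r,\eta_B)&=-\frac{w'}w\la Z_a,\eta_B\ra,\\
\cH_a(\xi_B,\eta_B)&=\frac{\kappa rw'}wY_a\la\xi_B,\eta_B\ra-\frac\ve\lambda\nabla^2_Bf_a(\xi_B,\eta_B).
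\end{align*}
They are $O(\sigma)$ by (a), \eqref{eq:h} and \eqref{eq:small}.

If $\xi$ is tangent, then $\kappa Y_a\xi_r+\mu\la U_a,\xi_\theta\ra=-\la Z_a,\xi\ra/r$. For $r\ge\ve$ the right side is $O(\delta+\sigma)$ by (a). For $r\le\ve$ the left side is $O(\delta)$, since $\delta\ge1/\sqrt2$. This proves (c).
\end{proof}

With $c_1=c_2=c_3=1$, the first three terms in (b) add up to $\la P_a\hat\xi,\hat\eta\ra$. The second fundamental form of $\Sigma_\ve$ is $A=-\sum G^{ab}\cH_aN_b$. We write $H=\tr A$.

\begin{lemma}\label{lem:A}
For every unit vector $\xi$ tangent to $\Sigma_\ve$ at a point with $r>0$,
\begin{align}
W^2|A(\xi,\cdot)|^2&\le kE(\xi)+\frac CmD(\xi)+C\sigma,\label{eq:A}\\
W^2|\la H,A(\xi,\xi)\ra|&\le\frac CmD(\xi)+C\sigma.\label{eq:H}
\end{align}
Here $|A(\xi,\cdot)|$ is the Hilbert--Schmidt norm.
\end{lemma}

\begin{proof}
Let $\eta$ be another unit tangent vector, and put $s=|\xi_\theta|+\delta+\sigma$. Applying Lemma \ref{lem:basic}(c) first to $\eta$ and then to $\xi$, we get
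\begin{equation}\label{eq:trade}
|\xi_r|\big(|Y|+|\la U_a,\eta_\theta\ra|\big)\le Cs.
\end{equation}
By (b), it follows that $\cH_a(\xi,\eta)=\la P_a\hat\xi,\hat\eta\ra+O(s/m+\sigma)$. We subtract $rW^{-2}\xi_r\la N_a,\eta\ra=0$ and use \eqref{eq:trade} again, together with $P_a\theta=Y_a\theta+U_a$. This gives
\[
\cH_a(\xi,\eta)=\Big\la P_a(\hat\xi-t\xi_r\theta)-\frac{r\xi_r}{W^2}Z_a,\ \eta\Big\ra+O(s/m+\sigma).
\]
The vector paired with $\eta$ has squared length
\[
|\xi_\theta|^2+\delta^4\xi_r^2+t\xi_r^2|Z_a|^2/W^2.
\]
By (a) and $\delta^2+t=1$, its length is at most $E(\xi)^{1/2}+C(\delta/m+\sigma)$. Therefore
\[
\big|\cH_a(\xi,\cdot)|_{T\Sigma_\ve}\big|^2\le\big(E(\xi)^{1/2}+Cs/m+C\sigma\big)^2\le E(\xi)+\frac CmD(\xi)+C\sigma.
\]
Summing over $a$, and using (a) and $E\le D$, proves \eqref{eq:A}.

For the mean curvature, (b) shows that the full trace of $\cH_a$ is
\begin{equation}\label{eq:fulltrace}
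\big(c_1-c_3+(2-k)t\big)Y_a+O(\sigma)=(2-k)tY_a+O(|Y|/m+\sigma).
\end{equation}
It also shows that, up to $O(\sigma W^2)$, the number $\cH_a(N_b,N_c)$ is $r^2$ times
\begin{multline*}
c_1\kappa^2Y_aY_bY_c+c_2\kappa\mu\big(Y_b\la U_a,U_c\ra+Y_c\la U_a,U_b\ra\big)\\
+c_3\mu^2\la P_aU_b,U_c\ra+\frac{(2-k)t}m\mu^2Y_a\la U_b,U_c\ra.
\end{multline*}
Each term is $O(|Y|)$; for the third this follows from \eqref{eq:cliff}. Hence the sum equals $\la P_cP_aP_b\theta,\theta\ra+O(|Y|/m)$. By (a) and \eqref{eq:cliff},
\[
\sum_{b,c}G^{bc}\cH_a(N_b,N_c)=(2-k)tY_a+O(|Y|/m+\sigma).
\]
Subtracting this from \eqref{eq:fulltrace} gives $|\tr_{\Sigma_\ve}\cH_a|\le C(|Y|/m+\sigma)$. On the other hand, (b) and the second inequality in (c) give
\[
|\cH_a(\xi,\xi)|\le C\big(|Y|\xi_r^2+D(\xi)+\sigma\big).
\]
We multiply these two bounds. Since $|Y|^2\xi_r^2\le C(D(\xi)+\sigma)$ by the first inequality in (c), we obtain \eqref{eq:H}.
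\end{proof}

\begin{proposition}\label{prop:main}
There are absolute constants $K$ and $m_0$ such that, if $m\ge m_0$ and \eqref{eq:small} holds, then the induced metric $g_\ve$ on $\Sigma_\ve$ satisfies
\[
\ric_{g_\ve}\ge\frac{m\rho}{32}\,W^{-7/4}g_\ve.
\]
\end{proposition}

\begin{proof}
For an orthonormal normal frame $\nu_1,\dots,\nu_k$, the Gauss equation reads
\[
\ric(\xi,\xi)=\overline{\ric}(\xi,\xi)-\sum_a\overline{\mathrm{Rm}}(\xi,\nu_a,\nu_a,\xi)+\la H,A(\xi,\xi)\ra-|A(\xi,\cdot)|^2.
\]
When we insert Lemmas \ref{lem:amb} and \ref{lem:A}, the terms $kE(\xi)$ cancel, and
\[
W^2\ric(\xi,\xi)\ge\Big(\frac K4-C\Big)\frac{D(\xi)}m+\Big(\frac m4-C\Big)\sigma.
\]
As $C$ is independent of $K$, we can choose $K\ge4C$ and then $m_0\ge\max\{8C,K+1\}$. The right side is then at least $m\sigma/8$. This proves the claim for $r>0$. Along $r=0$ we have $f=0$ and $dF=-\ve\,df$ is onto, so $\Sigma_\ve$ is smooth there, and the claim extends by continuity.
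\end{proof}

\subsection{Filling in a singular set}
From now on $K$ is fixed, and
\[
\beta=1-\frac k{2m}-\frac K{m^2}.
\]
We take $K$ large enough that $1-\beta^2\ge k/(d-1)$ for $m\ge m_0$. Then Lemma \ref{lem:V} gives
\begin{equation}\label{eq:Theta}
\ric_V\ge(d-1)\beta^2g_V,\qquad
\Theta:=\beta^d\,\frac{\vol(V)}{\vol(\S^d)}=\Big(\frac2e\Big)^{k/2}+O(1/m).
\end{equation}
The Ricci tensor of a metric $dr^2+\phi^2g_V+w^2g_B$ is block diagonal. As an endomorphism, its blocks in the directions $\partial_r$, $V$ and $B$ are
\begin{equation}\label{eq:warp}
\begin{gathered}
-d\,\frac{\phi''}\phi-j\frac{w''}w,\qquad
-\frac{\phi''}\phi+\frac{\ric_V-(d-1)\phi'^2}{\phi^2}-j\frac{\phi'w'}{\phi w},\\
-\frac{w''}w+\frac{\ric_B-(j-1)w'^2}{w^2}-d\,\frac{\phi'w'}{\phi w}.
\end{gathered}
\end{equation}
We write $u=O_2(r^s)$ if $r^{i-s}u^{(i)}$ is bounded near $r=0$ for $i=0,1,2$.

\begin{proposition}\label{prop:fill}
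Let $m\ge m_0$ and $0<\rho\le m^{-2}$. Let $g_*=dr^2+\phi_*^2g_V+w_*^2g_B$, where
\[
\phi_*=\beta r-\tfrac45\rho r^{5/4}+O_2(r^3),\qquad w_*=1-\rho r^{1/4}+O_2(r^2).
\]
Let $f:B\to\R^k$ have regular value $0$. For every sufficiently small $r_0$, the restriction of $g_*$ to $\{r\ge r_0\}$ extends smoothly over $X_f$, attached along $\{r=r_0\}$, with $\ric>(n-1)g$ on $X_f$.
\end{proposition}

\begin{proof}
The radial diffeomorphism $x\mapsto\lambda(r)^{1/2}x$, followed by a dilation, identifies $\Sigma_\ve$ with $X_f$ for some $\tau\le2\ve/r_0^2$. Fix $r_0$ and let $\ve\to0$. On $\{r_0/4\le r\le r_0\}$, the submanifold $\Sigma_\ve=\{Y=2\ve f/(\lambda r^2)\}$ converges smoothly to $\{Y=0\}$. Under nearest point projection in $\S^m$, the metrics $g_\ve$ converge smoothly there to
\[
g_0=dr^2+\big(\beta r-\tfrac45\rho r^{5/4}\big)^2g_V+(1-\rho r^{1/4})^2g_B.
\]
By Proposition \ref{prop:main}, $\ric_{g_0}\ge\frac{m\rho}{32}r^{-7/4}g_0$ on this region.

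Using a cutoff function of $r/r_0$, interpolate between the warping functions of $g_0$ and $g_*$ on $[r_0/2,3r_0/4]$. By \eqref{eq:warp}, the Ricci curvature of the new metric on $[r_0/4,r_0]$ differs from that of $g_0$ by an amount bounded independently of $r_0$. So it exceeds $n-1$ if $r_0$ is small. Fix such an $r_0$, for which also $\frac{m\rho}{32}(2r_0)^{-7/4}>n-1$. Finally, interpolate between $g_\ve$ and $g_0$ on $[r_0/4,r_0/2]$. For small $\ve$ this preserves the strict inequality.
\end{proof}

\section{Unbounded topology at large volume}\label{sec:top}

\subsection{Closed manifolds}
Take $B=\S^j$ and define
\[
M_f=X_f\cup_{V\times\S^j}(V\times D^{j+1}).
\]
The point of the next proposition is that the volume bound does not depend on $f$.

\begin{proposition}\label{prop:closed}
Let $m\ge m_0$, let $f:\S^j\to\R^k$ have regular value $0$, and let $v<\Theta$. Then $M_f$ has a metric with $\ric\ge(n-1)g$ and $\cV(M_f,g)>v$.
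\end{proposition}

\begin{proof}
Constants in this proof may depend on $m$. Let $\chi$ be a cutoff function equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. For $0<r\le\pi/2$, set
\[
\phi_*=\beta\sin r-\tfrac45\rho\chi r^{5/4},\qquad w_*=\cos r-\rho\chi r^{1/4}.
\]
For small $\rho$ this defines a smooth metric $g_*$ on the interior of $V\times D^{j+1}$. By \eqref{eq:Theta}, replacing $\ric_V$ by $(d-1)\beta^2$ in \eqref{eq:warp} gives lower bounds for its three Ricci blocks. For $\rho=0$, all three equal $n-1$. Near $r=0$ they have the form
\[
n-1+\rho r^{-7/4}\big(c+O(r^2+\rho r^{1/4})\big),
\]
where $c$ is, respectively,
\[
\frac d{4\beta}-\frac{3j}{16},\qquad
\frac1{4\beta}+\frac{2(d-1)}\beta+\frac j4,\qquad
\frac d4-\frac3{16}.
\]
These numbers are positive. So there is $r_1>0$, independent of small $\rho$, such that $\ric\ge(n-1)g_*$ on $\{r\le r_1\}$. On $\{r\ge r_1\}$ we have $\ric\ge(n-1-O(\rho))g_*$.

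Now apply Proposition \ref{prop:fill} and rescale by a factor $1-O(\rho)$. We obtain a metric on $M_f$ with $\ric\ge(n-1)g$. As $\rho$ and $r_0$ tend to zero, the volume of the part $\{r\ge r_0\}$ tends to
\[
\beta^d\vol(V)\vol(\S^j)\int_0^{\pi/2}\sin^dr\cos^jr\,dr=\Theta\vol(\S^n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Take $k=1$ and write $n=2\ell+j-1$ with $j\in\{1,2\}$, so that $\ell=\lfloor n/2\rfloor$. Choose $f$ such that $\{f\ge0\}$ is a union of $q$ disjoint discs $A_1,\dots,A_q\subset\S^j$, in cyclic order if $j=1$. Proposition \ref{prop:closed} and \eqref{eq:Theta} give the required metric on the connected manifold $M_f$. For large $n$ its volume ratio exceeds $1/2$, so $M_f$ is simply connected.

For $1\le i<q$, join $\partial A_i$ to $\partial A_{i+1}$ by an embedded arc $\alpha_i$ that is transverse to both and otherwise lies in $\{f<0\}$. In $X_f$ consider
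\[
S_i=\{x''=0,\ z\in A_i\},\qquad T_i=\{x'=0,\ z\in\alpha_i\}.
\]
These are embedded spheres of complementary dimensions $\ell+j-1$ and $\ell$. The sphere $T_i$ meets each of $S_i$ and $S_{i+1}$ in one point, where $x=0$, and misses the other $S_{i'}$. At such a point the tangent space of $X_f$ is $\R^\ell\oplus\R^\ell\oplus\ker df$, so the intersection is transverse. The intersection matrix thus has rank $q-1$, and $b_\ell(M_f)\ge q-1$.
\end{proof}

Every step of the construction is invariant under $\SO(\ell)\times\SO(\ell)$ when $k=1$. For $j=1$ the fixed points are the $2q$ points where $x=0$ and $f=0$.

\subsection{Open manifolds}

\begin{proof}[Proof of Theorem \ref{thm:open}]
Take $k$, $j$ and $\ell$ as in the last proof. Let $B=\R^j/2\pi\mathbb Z^j$ be flat and $f=\sin z_1$. On $(0,\infty)$ put
\[
\psi(r)=\int_0^r\frac{s^{-3/4}}{4(1+s^2)}\,ds,\qquad
\phi_*=\int_0^r(\beta-\rho\psi),\qquad w_*=1-\rho\psi.
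\]
The functions $\psi$ and $r\psi'$ are bounded, $\psi=r^{1/4}+O_2(r^2)$, and $0<-r\psi''\le3\psi'$. For small $\rho$ we have $\phi_*\le r$, $\frac12\le\phi_*'\le\beta$ and $\frac12\le w_*\le1$. By \eqref{eq:Theta}, the block of \eqref{eq:warp} along $V$ is then positive. The radial block and the block along $B$ are at least
\[
\frac{\rho\psi'}r(d-6j)\qquad\text{and}\qquad
\frac{\rho\psi'}{rw_*}\Big(\frac d2-3-O(\rho)\Big),
\]
which are also positive. Proposition \ref{prop:fill} gives a complete metric with $\ric>0$ on $X_f\cup([r_0,\infty)\times V\times B)$. Let $M$ be the cover induced by $\R^j\to B$. It is diffeomorphic to
\[
\{(x,z)\in\R^{2\ell}\times\R^j:\ |x'|^2-|x''|^2=\tau\sin z_1\}.
\]
For $j=1$ this contains an infinite chain of spheres $S_i,T_i$ as above, so $b_\ell(M)=\infty$. For $j=2$ it is the product of that manifold with $\R$.

As $r\to\infty$, $\phi_*/r\to\beta_\infty=\beta-\rho\psi(\infty)$ and $w_*\to w_\infty>0$. Given $\eta>0$, the metric on $\{r\ge R_1\}$ is therefore $(1+\eta)$-bi-Lipschitz to $dr^2+\beta_\infty^2r^2g_V+w_\infty^2|dz|^2$ when $R_1$ is large. A point $(r,\theta,z)$ of this region lies within distance $(1+\eta)(r^2+w_\infty^2|z|^2)^{1/2}+\mathrm{const}$ of a fixed base point. Letting $\eta\to0$, we conclude that
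\[
\avr(M)\ge\beta_\infty^d\,\frac{\vol(V)}{\vol(\S^d)}.
\]
The right side tends to $\Theta$ as $\rho\to0$, and \eqref{eq:Theta} finishes the proof.
\end{proof}

\subsection{Optimality of the constant}
We use the following facts about noncollapsed limits $Z$ of $n$-manifolds with $\ric\ge0$.
\begin{enumerate}
\item[(i)] Volume converges, volume cones are metric cones, and lines split off. Tangent cones are metric cones. Regular points are dense and have neighborhoods homeomorphic to $\R^n$ \cite{CC96,CC97}.
\item[(ii)] If $Z=\R\times C(L)$ and $n\ge4$, then $L$ is an $\mathrm{RCD}(n-3,n-2)$ space, and in particular is connected \cite{Gig,Ket}. A homogeneous finite-dimensional $\mathrm{RCD}$ space is a Riemannian manifold \cite{Ber,San}.
\item[(iii)] If a complete $n$-manifold has $\ric\ge0$ and $\vol(B_1(x))\ge v_0>0$, then every nontrivial group of isometries moves some point of $B_1(x)$ by at least $c(n,v_0)>0$ \cite{PR}.
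\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:opt}]
Let $G=\SO(p+1)\times\SO(p+1)$. Suppose that $M_i$ satisfy the hypotheses and that their numbers of fixed points tend to infinity.

We first show that the actions subconverge under any rescaling centered at fixed points. Let $\|\gamma\|$ be the maximal displacement of $\gamma\in G$ on the rescaled ball of radius $R$. This is subadditive and invariant under conjugation. Given $\eta>0$, Bishop--Gromov packing gives $J=J(n,R,\eta)$ such that among any $J+1$ elements of $G$, two satisfy $\|\gamma^{-1}\gamma'\|\le\eta$. Apply this to the plane rotations by the angles $l\pi/(2J)$, $0\le l\le J$, in one factor. We find a rotation by an angle $s\in[\pi/(2J),\pi/2]$ of norm at most $\eta$. Every plane rotation by an angle at most $s$ in that factor is a product of two of its conjugates, as one sees in $\SO(3)$, and so has norm at most $2\eta$. An element near the identity is a product of at most $p+1$ small plane rotations. Hence the actions are equicontinuous, and Arzel\`a--Ascoli applies.

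Next we find a cone with a fixed ray. By packing, every finite subset of $M_i$ has a subset containing a fraction $c(n)$ of its points, with diameter at most one tenth as large. Iterating, we get nested sets of fixed points $F^0\supset\dots\supset F^{I_i}$, each with at least two elements, where $I_i\to\infty$. Choose $x_i\in F^{I_i}$ and $y^l\in F^l$ with $d(x_i,y^l)\ge\frac12\diam F^l$. These distances decrease by a factor of at least $5$ at each step. The Bishop--Gromov ratio at $x_i$ is monotone with values in $[v,1]$. By pigeonholing, we can choose $y_i=y^l$ and $\Lambda_i\to\infty$ such that $d_i=d(x_i,y_i)\to0$ and the ratio varies by $o(1)$ on $[d_i/\Lambda_i,\Lambda_id_i]$. By (i), a subsequence of $(d_i^{-1}M_i,x_i)$ converges to a metric cone. The group $G$ fixes its vertex and the point $y=\lim y_i$, and hence the ray through $y$.

A tangent cone at $y$ has the form $Z=\R\times C(L)$. By a diagonal argument it is an equivariant limit of rescalings of $(M_i,y_i)$. The group $G$ fixes the axis and acts on $L$. By Bishop--Gromov and volume convergence,
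\begin{equation}\label{eq:volL}
\vol(L)\ge v\vol(\S^{2p}).
\end{equation}
By (iii), the fixed set of each factor of $G$ is nowhere dense in $Z$. So some regular point of $Z$ is fixed by neither factor. Its stabilizer contains a conjugate of $\SO(p)\times\SO(p)$, since this holds at all points of $M_i$. The isotropy representation of that subgroup is a sum of two inequivalent irreducible modules. The stabilizer contains neither factor of $G$, so its identity component is exactly this conjugate. The corresponding orbit $O\subset L$ is therefore finitely covered by $\S^p\times\S^p$.

By invariance of domain, the $n$-manifold $\R\times(0,\infty)\times O$ contains a neighborhood of the regular point. Thus $O$ is open and closed in $L$, and $L=O$. By (ii), $L$ is a Riemannian manifold with $\ric\ge2p-1$. Its metric is $G$-invariant, so it lifts to a product of two round spheres, each of squared radius at most $(p-1)/(2p-1)$. By \eqref{eq:v2p}, $\vol(L)\le v_{2p}\vol(\S^{2p})$. This contradicts \eqref{eq:volL}.
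\end{proof}

\section{Exotic spheres of large volume}\label{sec:exotic}

We now take $k=2$ and $j=3$, so that $n=2\ell+1$. Identifying $\R^{2\ell}$ with $\C^\ell$ by $u=x'+\sqrt{-1}\,x''$, we have $Q(u)=u_1^2+\dots+u_\ell^2$.

\begin{proof}[Proof of Theorem \ref{thm:exotic}]
For the standard sphere we use the round metric. By Brieskorn \cite{Bri}, every other homotopy $n$-sphere that bounds a parallelizable manifold is the link of a singularity
\[
u_1^2+\dots+u_\ell^2+P(z_1,z_2)=0.
\]
Here $P=z_1^3+z_2^{6s-1}$ for some $s\ge1$ if $\ell$ is odd, and $P=z_1^3+z_2^2$ if $\ell$ is even.

The map $f=-P|_{\S^3}$ has regular value $0$. For small $\tau$, intersect the hypersurface $\{Q(u)+\tau P(z)=0\}$ with the two faces of $\partial(D^{2\ell}\times D^4)$. The part in $D^{2\ell}\times\S^3$ is $X_f$. Nearest point projection identifies the part in $\S^m\times D^4$ with $V\times D^4$. After rounding corners, the intersection is therefore $M_f$. The weighted Euler vector field is tangent to the hypersurface, and points strictly outward along both faces and along the unit sphere. Its flow shows that $M_f$ is diffeomorphic to the link. The coefficient $\tau$ is removed by rescaling $z_1$ and $z_2$. The theorem now follows from Proposition \ref{prop:closed} and \eqref{eq:Theta} with $k=2$.
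\end{proof}

\begin{thebibliography}{HNW25}

\bibitem[And90]{And} M. T. Anderson, \emph{On the topology of complete manifolds of non-negative Ricci curvature}, Topology \textbf{29} (1990), 41--55.

\bibitem[Ber89]{Ber} V. N. Berestovskii, \emph{Homogeneous manifolds with an intrinsic metric. II}, Siberian Math. J. \textbf{30} (1989), 180--191.

\bibitem[B\"oh99]{Boh} C. B\"ohm, \emph{Non-compact cohomogeneity one Einstein manifolds}, Bull. Soc. Math. France \textbf{127} (1999), 135--177.

\bibitem[BGN03]{BGN} C. P. Boyer, K. Galicki and M. Nakamaye, \emph{Sasakian geometry, homotopy spheres and positive Ricci curvature}, Topology \textbf{42} (2003), 981--1002.

\bibitem[Bri66]{Bri} E. Brieskorn, \emph{Beispiele zur Differentialtopologie von Singularit\"aten}, Invent. Math. \textbf{2} (1966), 1--14.

\bibitem[CC96]{CC96} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996), 189--237.

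\bibitem[CC97]{CC97} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997), 406--480.

\bibitem[CN13]{CN} T. H. Colding and A. Naber, \emph{Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications}, Geom. Funct. Anal. \textbf{23} (2013), 134--148.

\bibitem[CR21]{CR} R. J. Conlon and F. Rochon, \emph{New examples of complete Calabi--Yau metrics on $\C^n$ for $n\ge3$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021), 259--303.

\bibitem[Gig13]{Gig} N. Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.

\bibitem[GS77]{GS} K. Grove and K. Shiohama, \emph{A generalized sphere theorem}, Ann. of Math. \textbf{106} (1977), 201--211.

\bibitem[Her75]{Her} H. Hern\'andez-Andrade, \emph{A class of compact manifolds with positive Ricci curvature}, Proc. Sympos. Pure Math. \textbf{27}, Part 1 (1975), 73--87.

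\bibitem[HNW25]{HNW} E. Hupp, A. Naber and K.-H. Wang, \emph{Lower Ricci curvature and nonexistence of manifold structure}, Geom. Topol. \textbf{29} (2025), 443--477.

\bibitem[KN77]{KN} L. H. Kauffman and W. D. Neumann, \emph{Products of knots, branched fibrations and sums of singularities}, Topology \textbf{16} (1977), 369--393.

\bibitem[Ket15]{Ket} C. Ketterer, \emph{Cones over metric measure spaces and the maximal diameter theorem}, J. Math. Pures Appl. \textbf{103} (2015), 1228--1275.

\bibitem[LMZ26]{LMZ} C. Li, M. Miao and K. Zhang, \emph{The sharp volume gap for K\"ahler manifolds with positive Ricci curvature}, arXiv:2608.08193.

\bibitem[Li86]{PLi} P. Li, \emph{Large time behavior of the heat equation on complete manifolds with non-negative Ricci curvature}, Ann. of Math. \textbf{124} (1986), 1--21.

\bibitem[Li19]{YLi} Y. Li, \emph{A new complete Calabi--Yau metric on $\C^3$}, Invent. Math. \textbf{217} (2019), 1--34.

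\bibitem[Men00]{Men} X. Menguy, \emph{Noncollapsing examples with positive Ricci curvature and infinite topological type}, Geom. Funct. Anal. \textbf{10} (2000), 600--627.

\bibitem[Mun10]{Munn} M. Munn, \emph{Volume growth and the topology of manifolds with nonnegative Ricci curvature}, J. Geom. Anal. \textbf{20} (2010), 723--750.

\bibitem[PR18]{PR} J. Pan and X. Rong, \emph{Ricci curvature and isometric actions with scaling nonvanishing property}, arXiv:1808.02329.

\bibitem[Per94]{Per94} G. Perelman, \emph{Manifolds of positive Ricci curvature with almost maximal volume}, J. Amer. Math. Soc. \textbf{7} (1994), 299--305.

\bibitem[Per97]{Per97} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in Comparison Geometry, MSRI Publ. \textbf{30} (1997), 157--163.

\bibitem[Rei24]{Rei} P. Reiser, \emph{Examples of tangent cones of non-collapsed Ricci limit spaces}, arXiv:2409.11954.

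\bibitem[San20]{San} J. Santos-Rodr\'iguez, \emph{Invariant measures and lower Ricci curvature bounds}, Potential Anal. \textbf{53} (2020), 871--897.

\bibitem[Sz\'e19]{Sze} G. Sz\'ekelyhidi, \emph{Degenerations of $\C^n$ and Calabi--Yau metrics}, Duke Math. J. \textbf{168} (2019), 2651--2700.

\bibitem[Wra97]{Wra} D. Wraith, \emph{Exotic spheres with positive Ricci curvature}, J. Differential Geom. \textbf{45} (1997), 638--649.

\end{thebibliography}
\end{document}
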